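# Explicit bounds for Fano varieties and for singularities of Fano fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit constant in the McKernan–Shokurov conjecture in every relative dimension, solving a problem posed by Birkar. The base of an $\epsilon$-lc Fano type fibration of relative dimension $r$ is generalised $\delta$-lc for $\delta=\epsilon^{2^r}/2^{2^{2^{11r^2}}}$. The main step is an explicit form of the Borisov–Alexeev–Borisov theorem for $\epsilon$-lc Fano varieties of any dimension. One step uses a determinant lemma that Averkov, Krümpelmann and Nill apply to lattice simplices.

## 1. Introduction

We work over $\mathbb C$. Boundaries have rational coefficients, and $0<\epsilon\le1$.

Let $f:X\to Z$ be a contraction of relative dimension $r$ with $\dim Z>0$. Let $(X,B)$ be an $\epsilon$-lc pair such that $K_X+B\sim_{\mathbb Q}0$ over $Z$ and $-K_X$ is big over $Z$. We call this an *$\epsilon$-lc Fano type fibration*. For a prime divisor $S$ over $Z$ put

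$$b(S)=\inf\{a(E,X,B)/e:\ \operatorname{ord}_E|_{\mathbb C(Z)}=e\operatorname{ord}_S,\ e\ge1\},\tag{1}$$

where $a$ denotes log discrepancy. Then $1-b(S)$ is the coefficient of $S$ in the discriminant of the canonical bundle formula. The base is *generalised $\delta$-lc* if $b(S)\ge\delta$ for all $S$.

Birkar [Bi4] proved the conjecture of McKernan and Shokurov that this holds for some $\delta(r,\epsilon)>0$. After his Theorem 1.1 he calls it "an important open problem" to describe $\delta$ explicitly. The constants in his proof of the Borisov–Alexeev–Borisov (BAB) conjecture [Bi1, Bi2] are likewise not explicit.

### Previous results

- For $r=1$, the optimal $\delta$ is due to Han–Jiang–Luo [HJL] when $\epsilon=1$ and to B. Chen [Ch1] in general.
- For toric fibrations, B. Chen [Ch2] gave explicit bounds of order $\epsilon^{2^r}$ for the singularities of $Z$ and the reciprocals of fibre multiplicities. His examples show that the exponent $2^r$ cannot be lowered.
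- Bie–Du–Yu [BDY], building on Jiao [Ji], found the optimal powers of $\epsilon$ for anticanonical volumes and log canonical thresholds. Their proof includes a relative discrepancy estimate of order $\epsilon^{2^r}$. Their constants come from BAB and are not explicit.
- Explicit anticanonical volume bounds are known for smooth Fano varieties [KMM], for toric ones, for $\epsilon$-lc threefolds [JZ], and for canonical fourfolds [Bi5].

To my knowledge, no explicit volume or birationality bound was known in arbitrary dimension, even for terminal Fano varieties.

### New results

Put

$$M(d,\epsilon)=2^{(2/\epsilon)^{2^{10d^2}}},\qquad C_r=2^{2^{2^{11r^2}}}.$$

**Theorem A.** *Let $X$ be an $\epsilon$-lc Fano variety of dimension $d$. There is a positive integer $m\le M(d,\epsilon)$ such that $|-jK_X|$ defines a birational map for all $j\ge m$, and $(-mK_X)^d\le M(d,\epsilon)$.*

**Theorem B.** *The base of an $\epsilon$-lc Fano type fibration of relative dimension $r\ge1$ is generalised $\delta$-lc for*

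$$\delta=\epsilon^{2^r}/C_r.$$

*In particular, fibres over codimension one points have multiplicities at most $1/\delta$, and $Z$ is $\delta$-lc if $K_Z$ is $\mathbb Q$-Cartier.*

**Corollary C (explicit BAB).** *Let $X$ be an $\epsilon$-lc Fano variety of dimension $d$. Put $\alpha=\epsilon^{2^d-1}/C_d$ and $J=\lceil (dM(d,\epsilon)/\alpha)^d\rceil$. Then:*

1. *$(X,\alpha\Gamma)$ is lc for every effective $\Gamma\sim_{\mathbb Q}-K_X$.*
2. *$(-K_X)^d\le(d/\alpha)^d$.*
3. *$-2(d+1)^2(d+2)!\,J!\,K_X$ is Cartier and very ample.*

The power of $\epsilon$ in Theorem B is optimal by [Ch2]. I do not claim that $C_r$ or $M(d,\epsilon)$ is close to optimal.

### Method and credit

Averkov, Krümpelmann and Nill [AKN] bound the barycentric coordinates of an extremal lattice point in a simplex. If the remaining coordinates are too small compared with the leading ones, simultaneous approximation produces a forbidden lattice point. Iterating the resulting inequality gives Sylvester-type growth.

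In Proposition 3.2 we apply their determinant lemma at an extremal valuation. Proposition 5.3, the main new step, resembles their argument in that we approximate the coefficients of pluri-anticanonical divisors simultaneously. If $-K_X$ were too small, this would produce a forbidden integral divisor.

The projection step in Section 3 is Jiao's method, in the relative form of [BDY], from which I also take the use of characteristic polynomials. It is reproved here with constants. Restriction to non-klt centres follows [HMX1, HMX2, Bi1]. Comparing nef divisors with a bounded model is an idea from [Bi3]. The induction through Mori fibre spaces is as in [BDY].

## 2. Conventions and quoted results

A *valuation* of a function field over $\mathbb C$ means a positive rational multiple of some $\operatorname{ord}_E$. It is *integral* if it is $\mathbb Z$-valued. Its restriction to a subfield containing $\mathbb C$ is trivial or a valuation. Log discrepancies and the function $b$ are extended homogeneously.

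A *form* is a symbol $\omega=\sigma^{1/l}$, where $\sigma$ is a nonzero rational $l$-canonical form. Put

$$a_\omega(c\operatorname{ord}_E)=c\,(1+\operatorname{ord}_E(\sigma)/l).$$

This is the log discrepancy of the sub-pair $(Y,-\operatorname{div}\omega)$ on any proper normal model $Y$. Every sub-pair with $K_Y+B\sim_{\mathbb Q}0$ arises from a form. By the ramification formula, $a_\omega(w)$ is unchanged when $\omega$ and $w$ are extended to a finite field extension.

We freely use Kawamata–Viehweg vanishing, the negativity lemma and the Kollár–Shokurov connectedness theorem [KM, Ko2]. We also use terminal models and Mori fibre spaces from [BCHM], and the following three results.

**(D) Determinant lemma** [AKN, Lemma 2.1]. If $A$ is a real square matrix with $0<|\det A|<1$, then $\|Ay\|_\infty<1$ for some nonzero integer vector $y$.

**(CBF) Canonical bundle formula** [Ka, Am, FG]. Let $f:E\to F$ be a contraction and $(E,B)$ a sub-pair with $K_E+B\sim_{\mathbb Q}f^*D$. Assume that it is sub-klt over the generic point of $F$. Assume also that, for the crepant boundary $B'$ on a log resolution, the direct image of $\mathcal O(\lceil -B'\rceil)$ on $F$ has rank one. Define $b$ by (1). Then on every sufficiently high resolution $W$ of $F$,

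$$D|_W\sim_{\mathbb Q}K_W+\sum_S(1-b(S))S+M_W,$$

where $M_W$ is nef over any base over which $F$ is projective. If $B\ge0$, the rank condition is automatic, and $b(S)\le1$ for prime divisors $S$ on $F$.

**(AS) Cutting non-klt centres** (Angehrn–Siu; see [Ko2, §6], [HMX1, §2.3], [HMX2, §7]). Let $X$ be projective and klt, $L$ an ample $\mathbb Q$-Cartier Weil divisor, and $x\ne y$ smooth points. Write $\Delta\prec n$ if $0\le\Delta\sim_{\mathbb Q}n'L$ for some $n'<n$.

Call $(\Delta,G)$ *adapted* if, after possibly switching $x$ and $y$:

- $(X,\Delta)$ is lc near $x$ and is not klt at $y$;
- there is exactly one lc place whose centre contains $x$, and this centre is $G$.

For $g=\dim G>0$ put $\ell(G)=2g\,(L^g\cdot G)^{-1/g}$. Suppose that $\Delta\prec n$ and that $(\Delta,G)$ is adapted or equals $(0,X)$.

If $g>0$, there is an adapted $(\Delta',G')$ with $\dim G'<g$ and $\Delta'\prec n+\ell(G)$. If $g=0$, then for every integer $j\ge n$ some section of $K_X+jL$ vanishes at exactly one of $x,y$.

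## 3. An explicit inequality for log discrepancies

Let $k=\mathbb C(Z)$, let $\nu$ be the order along a prime divisor of $Z$, and choose $t\in k$ with $\nu(t)=1$. A valuation of a finitely generated extension of $k$ is *relevant* if its restriction to $k$ is a nonnegative multiple of $\nu$. A form is *$\epsilon$-lc near $\nu$* if $a_\omega(w)\ge\epsilon$ for every relevant integral $w$.

**Lemma 3.1.** *Let $h_1,\dots,h_n$ be nonzero rational functions, and let $l$ be a positive integer with $1-1/l\ge\epsilon$. Suppose*

$$a_\omega(w)-\tfrac1l\min_iw(h_i)\ge\epsilon$$

*for all relevant integral $w$. Then $h^{-1/l}\omega$ is $\epsilon$-lc near $\nu$ for a general $\mathbb C$-linear combination $h$ of the $h_i$.*

*Proof.* On a suitable smooth model projective over $Z$, write $\operatorname{div}h=\Phi+H$, with $\Phi$ fixed and $H$ general in a free system. By Bertini we may assume that $\operatorname{div}\omega$, $\Phi$ and $H$ together have simple normal crossing support.

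Shrink $Z$ around the generic point of the divisor of $\nu$, so that all remaining components are relevant. Components of $H$ have log discrepancy $1-1/l$. The others have log discrepancy at least $\epsilon$ by hypothesis. A simple normal crossing sub-pair with coefficients at most $1-\epsilon$ is sub-$\epsilon$-lc. ∎

For a projective variety $V$ over $k$ with a given embedding, the *polar degree* of a form on $k(V)$ is the degree of the negative part of its divisor on the normalisation of $V$.

**Proposition 3.2.** *Let $r\ge1$. Let $\omega$ be a form on $k(\mathbb P^r)$ that is $\epsilon$-lc near $\nu$ and has polar degree at most $s$. Then for every relevant $w$,*

$$a_\omega(w)\ge(\epsilon/s^{2r})^{2^r}\,w(t).$$

*Proof.* In the chart $x_0=1$ put $x=x_r$ and $k'=k(x_1,\dots,x_{r-1})$. Write

$$\omega=(Q/P)^{1/l}\,\omega_0\wedge dx,\qquad \omega_0=\omega_Z\wedge dx_1\wedge\dots\wedge dx_{r-1},$$

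where $\omega_Z$ is a rational top form on $Z$. Here $P,Q$ are coprime homogeneous polynomials of degrees $p\le sl$ and $p-(r+1)l$. In particular $s\ge2$. After a linear change of coordinates, $P$ is monic of degree $p$ in $x$.

We count roots in $\overline{k'}$ with multiplicity. Each root of $P$ has multiplicity less than $l$, because $\omega$ is $\epsilon$-lc near $\nu$.

*Step 1: the extremal disc.* Let $u$ be a relevant valuation of $k'$, and extend it to $\overline{k'}$. The divisorial extensions of $u$ to $k'(x)$ are the restrictions of the Gauss valuations

$$w_{\alpha,\rho}\Big(\sum c_j(x-\alpha)^j\Big)=\min_j\,(u(c_j)+j\rho),\qquad \alpha\in\overline{k'},\ \rho\in\mathbb Q.$$

Such a valuation depends only on the disc $\{\beta:u(\beta-\alpha)\ge\rho\}$. It is monomial over $k'(\alpha)$, so

$$\varphi_\alpha(\rho):=a_\omega(w_{\alpha,\rho})=a_{\omega_0}(u)+\rho+\tfrac1l\,w_{\alpha,\rho}(Q/P).$$

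This function of $\rho$ is piecewise linear. Its left slope is

$$1+\tfrac1l\big(\#\{\text{roots of }Q\text{ in the disc}\}-\#\{\text{roots of }P\text{ in the disc}\}\big).$$

The right slope is given by the same formula for the open disc. All slopes lie in $[-s,s]$. They are negative for $\rho\ll0$, and positive for $\rho\gg0$ or when the disc contains no root of $P$.

Hence $b(u)=\min_{\alpha,\rho}\varphi_\alpha(\rho)$ exists. Choose a minimising disc $\mathcal D$ with the smallest possible parameter $\rho_0$. Let $i$ be the number of roots of $Q$ in $\mathcal D$, and put $\sigma=i+l$. The left slope at $\rho_0$ is negative and all right slopes are nonnegative. Therefore:

$$\mathcal D\text{ contains more than }\sigma\text{ roots of }P\text{, and each open subdisc contains at most }\sigma.\tag{2}$$

*Step 2: the determinant lemma.* We claim that

$$b(u)\ge\epsilon^2/(4s^2)\ge\epsilon':=\epsilon^2/s^4\quad\text{if }u\text{ is integral}.\tag{3}$$

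We may assume that $u$ has value group $\mathbb Z$. By (2), $\mathcal D$ has fewer than $s$ conjugates over the henselisation of $k'$.

Let $\alpha$ be the average of the roots of $P$ in $\mathcal D$. It lies in $\mathcal D$ because the residue characteristic is zero, and it is fixed by the stabiliser of $\mathcal D$. So $k'(\alpha)$ has value group $\frac1e\mathbb Z$ with $e\le s$.

For integers $q\ge1$ and $n$, the valuation $qe\,w_{\alpha,n/(qe)}$ is relevant and integral. The slope bound gives

$$\epsilon\le qe\,b(u)+s\,|n-qe\rho_0|.\tag{4}$$

If (3) fails, choose $\beta$ with $\max(0,b(u))<\beta<\epsilon^2/(4s^2)$. The matrix

$$\frac2\epsilon\begin{pmatrix}e\beta&0\\-se\rho_0&s\end{pmatrix}$$

has determinant in $(0,1)$. By (D) there is an integer vector $(q,n)\ne0$ with $|q|e\beta<\epsilon/2$ and $s|n-qe\rho_0|<\epsilon/2$. Then $q\neq0$, and we may take $q>0$. This contradicts (4) and proves (3).

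For $r=1$, the proposition is (3) with $u=\nu$.

*Step 3: projection.* Let $r\ge2$. We may assume $w(t)>0$. Put $u_0=w|_{k'}$, and take $\mathcal D,\rho_0,i,\sigma$ from Step 1 for $u_0$. Write $P_j=\partial_x^jP/j!$, and similarly $Q_j$. With new indeterminates $\lambda_{jj'}$, put

$$U=\sum_{0\le j\le\sigma<j'\le p}\lambda_{jj'}\big(P_j^{\,j'-\sigma}P_{j'}^{\,\sigma-j}\big)^{p!/(j'-j)}.$$

It is homogeneous of degree $p!(p-\sigma)$ in $x_0,\dots,x_r$. Extend valuations to polynomials in the $\lambda_{jj'}$ by taking the minimum over the coefficients.

For a root $\alpha$ of $P$ and any relevant $u$,

$$u(U(\alpha))/p!=\max_\rho\,(w_{\alpha,\rho}(P)-\sigma\rho).$$

Indeed, both sides equal the height at $\sigma$ of the Newton polygon of $P(\alpha+y)$. This height is finite because $l\le\sigma<p$. For $u=u_0$ and $\alpha\in\mathcal D$, the maximum is attained at $\rho_0$, by (2).

Also $w_{\alpha,\rho}(Q)\le u(Q_i(\alpha))+i\rho$, with equality for $u=u_0$, $\alpha\in\mathcal D$ and $\rho=\rho_0$. So the elements $\xi_\alpha=Q_i(\alpha)^{p!}/U(\alpha)$ satisfy

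$$a_{\omega_0}(u)+\frac{u(\xi_\alpha)}{p!\,l}\ge b(u),$$

with equality for $u=u_0$ and $\alpha\in\mathcal D$.

Let $N$ be the number of roots $\alpha$ that minimise $u_0(\xi_\alpha)$. By (2), $N>l$. Let $\xi$ be the $N$-th elementary symmetric function of the $\xi_\alpha$, and put $l'=N\,p!\,l$. Exactly one term of $\xi$ has least $u_0$-value. Hence

$$a_{\omega_0}(u)+u(\xi)/l'\ge b(u),\quad\text{with equality at }u_0.\tag{5}$$

Write $\xi=Q^\sharp/P^\sharp$ with $P^\sharp=\prod_\alpha U(\alpha)$. By symmetry in the roots, $P^\sharp$ and $Q^\sharp$ are polynomials over $k$ in the $\lambda_{jj'}$ and $x_0,\dots,x_{r-1}$. They are homogeneous in the latter variables, with

$$\deg P^\sharp\le p!\,p^2\le s^2l',\qquad \deg P^\sharp-\deg Q^\sharp=rl'.$$

Regard them as polynomials in the $\lambda_{jj'}$. Let $Q'$ be a coefficient of $Q^\sharp$ of least $u_0$-value. Let $P'$ be a general $\mathbb C$-linear combination of the coefficients of $P^\sharp$.

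The form $\omega'=(Q'/P')^{1/l'}\omega_0$ has polar degree at most $s^2$ on $\mathbb P^{r-1}_k$. It is $\epsilon'$-lc near $\nu$ by (3), (5) and Lemma 3.1. Moreover $a_{\omega'}(u_0)=b(u_0)\le a_\omega(w)$. Induction gives

$$a_\omega(w)\ge\big(\epsilon'/s^{4(r-1)}\big)^{2^{r-1}}w(t)=(\epsilon/s^{2r})^{2^r}w(t).\qquad∎$$

**Proposition 3.3.** *Let $V$ be a geometrically integral projective variety over $k$, of dimension $r\ge1$ and degree at most $D$, where $D\ge2$. Let $\omega$ be a form on $k(V)$ that is $\epsilon$-lc near $\nu$ and has polar degree at most $D$. Then for every relevant $w$,*

$$a_\omega(w)\ge(\epsilon/D^{5r})^{2^r}w(t).$$

*Proof.* Project $V$ birationally onto a hypersurface, and then finitely onto $\mathbb P^r_k$. The normalisation of $V$ is a cover of degree at most $D$. Its reduced branch divisor has degree at most $D(D-1)$.

Write $\omega=h^{1/l}\omega_1$, with $\omega_1$ a form on $k(\mathbb P^r)$, and let $u_0$ be the restriction of $w$. Extend $u_0$ to a Galois closure. Let $N$ be the number of conjugates of $h$ of least value, and let $\xi$ be the $N$-th elementary symmetric function of all the conjugates. Then $\omega'=\xi^{1/(Nl)}\omega_1$ satisfies

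$$a_{\omega'}(u)\ge\min\{a_\omega(w'):w'\text{ extends }u\}$$

for every $u$, with equality at $u_0$.

Ramification indices are at most $D$, so $\omega'$ is $(\epsilon/D)$-lc near $\nu$. In particular its poles on $\mathbb P^r_k$ have order less than one. Along a divisor outside the branch locus, its pole order is at most the largest pole order of $\omega$ above that divisor. So its polar degree is at most $D(D-1)+D=D^2$. Apply Proposition 3.2 at $u_0$. ∎

**Lemma 3.4.** *Let $\omega$ be a form on a function field $\mathcal F$ with $a_\omega\ge\epsilon$ on all integral valuations, and let $h\in\mathcal F^*$. Let $c\ge\epsilon$ be rational, and let $l$ be a positive integer with $cl\in\mathbb Z$ and $1-1/l\ge\epsilon$. For general $\lambda\in\mathbb C$, the form*

$$\omega'=t^c\,(h+\lambda t^{cl})^{-1/l}\,\frac{dt}t\wedge\omega$$

*on $\mathcal F(t)$ is $\epsilon$-lc near the valuation $\operatorname{ord}_t$ of $\mathbb C(t)$. If $u(h)>0$ and $w$ is the Gauss extension of $u$ with $w(t)=u(h)/(cl)$, then $a_{\omega'}(w)=a_\omega(u)$.*

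*Proof.* By Lemma 3.1 it suffices to show that, for relevant integral $w$,

$$a_{(dt/t)\wedge\omega}(w)+\max\{0,\ c\,w(t)-w(h)/l\}\ge\epsilon.$$

Suppose $w|_{\mathcal F}$ is a positive multiple of $\operatorname{ord}_E$. The divisor $E+\{t=0\}$ has normal crossings over the generic point of $E$, so the first term is at least $a_\omega(w|_{\mathcal F})\ge\epsilon$.

If $w|_{\mathcal F}$ is trivial, then $w$ comes from a closed point of $\mathbb A^1_{\mathcal F}$. At $t=0$ the second term is at least $c$. At any other point the first term is at least $1$.

The last assertion is the formula for Gauss valuations used in Step 1 above. ∎

**Corollary 3.5.** *Let $W$ be smooth and projective of dimension $g\ge1$. Let $|H|$ be free and birational, and put $\deg\Gamma=\Gamma\cdot H^{g-1}$. Let $(W,B)$ be sub-$\epsilon$-lc, with $\epsilon<1$ and $K_W+B\sim_{\mathbb Q}0$. Suppose $H^g\le D$ and $\deg B^+\le D-1$, where $D\ge2$ and $B^+$ is the positive part of $B$. Then every effective semiample $\mathbb Q$-divisor $\Gamma$ and every prime divisor $S$ on $W$ satisfy*

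$$\operatorname{ord}_S\Gamma\le(D^{5g}/\epsilon)^{2^g}\,\deg\Gamma\cdot a(S,W,B).$$

*Proof.* Assume $\operatorname{ord}_S\Gamma>0$. For $q$ large and divisible, write $\operatorname{div}h=q\Gamma-\Gamma'$ with $\Gamma'\in|q\Gamma|$ general. Put $l=q\deg\Gamma>0$.

Apply Lemma 3.4 with $c=1$ and $\operatorname{div}\omega=-B$. On the image of $W$, viewed over $\mathbb C(t)$, the form $\omega'$ has polar degree at most $\deg B^++1$. Now apply Proposition 3.3 to the Gauss extension of $\operatorname{ord}_S$ with $w(t)=\operatorname{ord}_S\Gamma/\deg\Gamma$. ∎

## 4. Counting divisor classes

Keep $W$, $H$ and $\deg$ as in Corollary 3.5. Let $W\to V$ be the morphism to the normalised image of $|H|$. A prime divisor has degree zero exactly when it is exceptional over $V$. Call two integral divisors *equivalent* if their difference is numerically equivalent to an integral combination of prime divisors of degree zero.

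**Lemma 4.1.** *If $H^g\le v$ and $v\ge16$, the effective integral divisors of degree at most $2v$ fall into at most $v^{2v^{6g}}$ equivalence classes.*

*Proof.* Map $V$ finitely and birationally onto a hypersurface $f(x_0,\dots,x_g,y)=0$, with $f$ monic in $y$ of degree $v_0=H^g$. The divisor $\partial_yf=0$ on $V$ has at most $v^2$ components. So there are at most $(2v+1)^{v^2}$ choices for the part of a divisor supported there.

Let $C$ be the remaining part on $V$, and suppose it has degree $e\ge1$. Take the product of the equations of general cones over the components of $C$, with multiplicities. Doing this twice gives homogeneous polynomials $p,p'$ of degree $e$ with

$$C=\min(\operatorname{div}p,\operatorname{div}p')\quad\text{on }V.$$

Let $\mathcal T$ be the affine algebraic set of tuples $(p,p',c,c_0,\dots,c_{v_0})$ satisfying

$$\operatorname{Res}_y(f,p+\lambda p')=c\sum_ic_i\lambda^i.$$

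Here $c$ and the $c_i$ are homogeneous in $x_0,\dots,x_g$, of degrees $e$ and $e(v_0-1)$. Let $\mathcal T^\circ$ be the open subset where $f$ divides neither $p$ nor $p'$, and the $c_i$ have no common factor.

The resultant is the norm of $p+\lambda p'$. So the greatest common divisor of its coefficients in $\lambda$ defines the push-forward of $\min(\operatorname{div}p,\operatorname{div}p')$ to $\mathbb P^g$. Thus this minimum has degree exactly $e$ at every point of $\mathcal T^\circ$, and every $C$ as above arises from such a point.

Let $T\to\mathcal T^\circ$ be a morphism from a smooth connected curve. Let $\mathcal C$ be the minimum of the divisors of $p$ and $p'$ on $W\times T$. For every $\tau\in T$ we have $\mathcal C_\tau\le\min(\operatorname{div}p_\tau,\operatorname{div}p'_\tau)$, with equality for general $\tau$. Both sides therefore always have degree $e$, and they differ only in components of degree zero. So the equivalence class is constant on each irreducible component of $\mathcal T^\circ$.

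The equations of $\mathcal T$ have degree at most $v$, and the number of variables is at most

$$2(e+1)^{g+1}+(v+2)(ev+1)^g\le v^{6g}.$$

By Bézout's inequality, $\mathcal T$ has at most $v^{v^{6g}}$ irreducible components. Allowing for all $0\le e\le 2v$, there are at most $(2v+1)^{v^2+1}v^{v^{6g}}\le v^{2v^{6g}}$ classes. ∎

## 5. Non-klt centres of small degree

In Sections 5 and 6, $X$ is an $\epsilon$-lc Fano variety of dimension $d$, with $\epsilon\le1/2$, and $L=-K_X$. Let $m$ be the least positive integer such that $|jL|$ is birational for all $j\ge m$. Fix a resolution $X'\to X$ that is an isomorphism over $X_{\rm reg}$.

For a subvariety $G$ meeting $X_{\rm reg}$, let $F$ be its normalisation and $\pi:W\to F$ a sufficiently high resolution. Choose the Weil divisor $L$ so that its support does not contain $G$, and put $N=L|_W$. We identify prime divisors on $F$ with their strict transforms on $W$.

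**Lemma 5.1.** *There is a set $\Omega\subset X_{\rm reg}$, the complement in $X$ of countably many proper closed subsets, with the following property. If $G$ meets $\Omega$, there is a $\mathbb Q$-divisor $R$ on $W$ such that*

$$K_W+N\sim_{\mathbb Q}R,\qquad R\ge K_{X'/X}|_W,\qquad (W,-R)\text{ is sub-}\epsilon\text{-lc}.$$

*Proof.* Subvarieties of $X$ form countably many families. Remove from $\Omega$ the closures of the images of non-dominant families. By Noetherian induction it suffices to treat the general member of a dominant family over an irreducible base $T$. Resolve the family and shrink $T$, to get a smooth projective morphism $\mathcal W\to T$ with $T$ smooth and $\mathcal W$ mapping to $X'$.

The field $\mathbb C(\mathcal W)$ is generated by $\mathbb C(X)$ and $\mathbb C(T)$. So functions on $T$ give a dominant generically finite morphism $\mathcal W\to X'\times\mathbb A^e$ for some $e$.

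Let $\mathcal R$ be its ramification divisor plus the pull-back of $K_{X'/X}$. Then $(\mathcal W,-\mathcal R)$ is crepant over $X\times\mathbb A^e$, hence sub-$\epsilon$-lc. Restrict to a general fibre. On higher resolutions use the crepant pull-back. ∎

Put $a(S)=a(S,W,-R)\ge\epsilon$. Shrink $\Omega$ so that it avoids the base locus of every nonempty $|jL|$ and lies in an open set embedded by $|mL|$.

Call $G$ an *exceptional centre* of $(X,\Delta)$ if exactly one divisor over $X$ has log discrepancy $\le0$ and centre containing $G$, and this divisor has log discrepancy $0$ and centre $G$.

**Lemma 5.2.** *Let $G$ meet $\Omega$, with $\dim G>0$. Suppose that $G$ is an exceptional centre of $(X,\Delta)$ with $\Delta\prec n$, or that $(\Delta,G)=(0,X)$. Then there is an effective $I\sim_{\mathbb Q}n'N$ on $W$, with $0\le n'\le n$, such that:*

1. *For every prime divisor $S$ on $F$, we have $a(S)-\operatorname{ord}_SI\le1/e_S$, where $e_S$ is the denominator of $\operatorname{ord}_SN$.*
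2. *If another non-klt centre of $(X,\Delta)$ meets $G$, then $\operatorname{ord}_SI\ge a(S)$ for some prime divisor $S$ on $W$.*

*Proof.* For $G=X$ take $R=K_{W/X}$ and $I=0$. Otherwise take a log resolution $\mu:Y\to X$ of $\Delta$ and $L$ that dominates $X'$. Write

$$K_Y+E+\Delta_Y=\mu^*(K_X+\Delta),$$

where $E$ is the lc place over $G$. Let $f:E\to F$ be the induced map and put $\Delta_E=\Delta_Y|_E$. Horizontal coefficients of $\Delta_E$ are less than one.

Let $D$ be an integer multiple of $L$, and put $A=\lceil\mu^*D-\Delta_Y\rceil$. Vanishing gives $R^1\mu_*\mathcal O(A-E)=0$. Hence

$$\mathcal O_X(D)\supset\mu_*\mathcal O_Y(A)\twoheadrightarrow\mu_*\mathcal O_E(A|_E).$$

So every section of the last sheaf over an affine open set is a rational function $h$ on $F$ satisfying $\operatorname{div}h+D|_F\ge0$ there. As $F\to X$ is finite, this means

$$f_*\mathcal O_E(\lceil f^*(D|_F)-\Delta_E\rceil)\subset\mathcal O_F(\lfloor D|_F\rfloor).\tag{6}$$

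For $D=0$, this shows that $f$ is a contraction and that (CBF) applies to $(E,\Delta_E)$. Let $b$ be the resulting function (1).

Let $S$ be a prime divisor on $F$. Choose $D$ and $h\in\mathbb C(F)$ with $\operatorname{ord}_S(\operatorname{div}h+D|_F)=-1/e_S$. If $b(S)>1/e_S$, all coefficients of $\operatorname{div}h+f^*(D|_F)-\Delta_E$ over the generic point of $S$ exceed $-1$. This contradicts (6). Hence

$$b(S)\le1/e_S.\tag{7}$$

Apply the same argument, with $D=0$, to $X'$ and the pull-back of $\Delta$. The function $b$ is then replaced by $b(S)-\operatorname{ord}_S(K_{X'/X}|_W)$, which is therefore at most $1$. By Lemma 5.1,

$$b(S)\le1+\operatorname{ord}_S(K_{X'/X}|_W)\le a(S).\tag{8}$$

Write $\Delta\sim_{\mathbb Q}n''L$ and choose a rational $n'\in(n'',n]$. The divisor $M_W+(n'-n'')N$ is nef and big, so it is $\mathbb Q$-linearly equivalent to some $M'\ge0$. By (CBF),

$$I:=\sum_S(a(S)-b(S))S+M'\sim_{\mathbb Q}n'N.$$

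Thus $I=\pi^*\pi_*I$, and $I\ge0$ by (8). Assertion 1 follows from (7).

Suppose another non-klt centre meets $G$. Take $Y$ high enough to extract a non-klt place over it. By connectedness in the fibres of $\mu$, the divisor $E$ meets a component of $\Delta_Y$ of coefficient at least one. This gives a vertical component of $\Delta_E$ of coefficient at least one. So $b(S)\le0$ for some $S$, which we may assume lies on $W$. Assertion 2 follows. ∎

**Proposition 5.3.** *Put $\kappa=12d2^d$. In the setting of Lemma 5.2, let $g=\dim G$ and suppose*

$$v\ge8d/\epsilon,\qquad (mL)^g\cdot G\le v,\qquad n\le m/v^\kappa.$$

*Then no other non-klt centre of $(X,\Delta)$ meets $G$, and $m\le2^{v^{7d}}$.*

*Proof.* Restricting $|mL|$ gives $mN\sim_{\mathbb Q}H+\Phi$, with $|H|$ free and birational and $\Phi\ge0$. Measure degrees with $H$. Since $H$ and $N$ are nef,

$$H^g\le m\deg N\le(mN)^g\le v.$$

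*Step 1: degree bounds.* Let $\Sigma$ be the sum of the $\pi$-exceptional prime divisors of positive degree. After further blow-ups, its components are smooth and disjoint.

A smooth projective variety of dimension $q$ with a free big divisor $H$ has $|K+(q+1)H|\ne\emptyset$, by the ramification formula for a morphism to $\mathbb P^q$. Also $H^1(W,K_W+(g+1)H)=0$. Lifting sections from $\Sigma$ if $\Sigma\neq0$, we find

$$\Gamma_0\in|K_W+\Sigma+(g+1)H|$$

containing no component of $\Sigma$.

Put $\Theta=I-R$. By Lemma 5.2(1), $\pi_*\Theta\ge0$. The divisor

$$\Psi=\Gamma_0-\Sigma+\Theta+(g+1)\Phi\sim_{\mathbb Q}\big(n'-1+(g+1)m\big)N$$

is the pull-back of its push-forward to $F$, which is effective. So $\Psi\ge0$ and $\deg\Psi\le(g+2)v$.

At a component $E$ of $\Sigma$, the inequality $\Psi\ge0$ reads

$$\operatorname{ord}_E(I+(g+1)\Phi)\ge a(E)\ge\epsilon.$$

Consequently

$$\deg\Sigma\le(g+2)v/\epsilon\le\tfrac38v^2.\tag{9}$$

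The coefficients of $-R$ are less than one. Along non-exceptional divisors we have $-R\le\Theta\le\Psi$. So the positive part of $-R$ has degree at most $\deg\Sigma+\deg\Psi$.

*Step 2: divisors on $F$.* Choose a general effective $A\sim_{\mathbb Q}N$ with small coefficients. The sub-pair $(W,A-R)$ is sub-$\epsilon$-lc, and $K_W+A-R\sim_{\mathbb Q}0$. Since $v\ge16d$, the positive part of its boundary has degree at most

$$\tfrac38v^2+(g+3)v\le v^2-1.$$

Apply Corollary 3.5 with $D=v^2$. With $\Lambda=v^{11d2^d}$, we obtain

$$\operatorname{ord}_S\Gamma\le\Lambda\,\deg\Gamma\cdot a(S)\quad\text{for every effective semiample }\Gamma.\tag{10}$$

Now $\deg I\le nv/m\le v^{1-\kappa}$, so (10) gives $\operatorname{ord}_SI\le a(S)/2$ for all $S$. Lemma 5.2(2) yields the first assertion. Lemma 5.2(1) yields $a(S)\le2/e_S$, and hence

$$a(S)\le2\quad\text{and}\quad e_S\le2/\epsilon\qquad\text{for all prime divisors }S\text{ on }F.\tag{11}$$

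In particular $q\,L|_F$ is integral for $q=\lfloor2/\epsilon\rfloor!\le v^v$.

*Step 3: simultaneous approximation.* For each multiple $j$ of $q$ in $[m,2m]$, choose a member of $|jL|$ not containing $G$. Let $D_j$ be its pull-back to $W$. Then $\pi_*D_j$ is integral and $\deg D_j\le2v$. Write

$$D_j=C_j+\sum_{E\subset\Sigma}\beta_{j,E}E+Z_j.$$

Here $Z_j$ consists of the components of degree zero, and $C_j$ of the non-$\pi$-exceptional components of positive degree. The divisor $C_j$ is integral, and $0\le\beta_{j,E}\le2v$.

Put $\eta=1/(\Lambda v^3)$. Label $j$ by the equivalence class of $C_j$ and the integers $\lfloor\beta_{j,E}/\eta\rfloor$. By Lemma 4.1 and (9), the number of labels is at most

$$v^{2v^{6d}}(\Lambda v^5)^{v^2}\le v^{3v^{6d}}.$$

Suppose $m>2^{v^{7d}}$. Then $m>v^{4v^{6d}}\ge q\,(v^{3v^{6d}}+1)$, so two indices $j>j'$ have the same label.

In $D_j-D_{j'}$, replace $C_j-C_{j'}$ by a numerically equivalent integral combination of prime divisors of degree zero. We obtain a divisor $\Xi$ with these properties:

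- $\Xi\equiv(j-j')N$, so $\Xi$ is nef;
- $\pi_*\Xi$ is integral;
- the components of $\Xi$ of positive degree lie in $\Sigma$ and have coefficients less than $\eta$.

Let $\phi:W\to\mathbb P^g$ be given by a general subsystem of $|H|$, and put $\Gamma=\phi^*\phi_*\Sigma$. Then $\Gamma\ge\Sigma$, it is linearly equivalent to a multiple of $H$, and $\deg\Gamma\le\frac38v^3$.

Let $V$ be the normalised image of $|H|$. The divisor $\eta\Gamma-\Xi$ is anti-nef over $V$ and has effective push-forward to $V$. By the negativity lemma, $\Xi\le\eta\Gamma$. For a prime divisor $S$ on $F$, (10) and (11) now give

$$\operatorname{ord}_S\Xi\le\eta\,\Lambda\cdot\tfrac38v^3\cdot2<1.$$

These coefficients are integers, so $\pi_*\Xi\le0$. Therefore

$$0<(j-j')N^g=\Xi\cdot N^{g-1}\le0,$$

a contradiction. ∎

## 6. Proof of Theorem A

Since $(\ell(X)L)^d>d^d$, there is $\Gamma_*\prec\ell(X)$ with multiplicity at least $d$ at a smooth point. Then $(X,\Gamma_*)$ is not klt. Remove $\operatorname{Supp}\Gamma_*$ from $\Omega$.

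The system $|(m-1)L|$ is not birational. So there are distinct $x,y\in\Omega$ such that no section of $(m-1)L$ vanishes at exactly one of them. If the system is nonempty, take two points of $\Omega$ in a very general fibre of its map. Otherwise any two points will do.

Put $\theta=25d^22^d$ and $u_0=8d/\epsilon$. Let $u\ge u_0$, and choose $n_0>0$ with $m/n_0>u^{\theta^d}$.

Start from $(\Delta_0,G_0)=(0,X)$ and apply (AS) repeatedly. We get adapted pairs $(\Delta_i,G_i)$ for $1\le i\le p$, where $p\le d$, with

$$\Delta_i\prec n_i,\qquad n_{i+1}=n_i+\ell(G_i),\qquad \dim G_p=0.$$

Since $K_X+mL=(m-1)L$, the choice of $x,y$ forces $n_p>m$.

Let $i$ be the largest index with $m/n_i>u^{\theta^{p-i}}$. It exists, and $i<p$. Put $u'=u^{\theta^{p-i-1}}$. Then

$$m/n_{i+1}\le u',\qquad m/n_i>(u')^\theta.$$

It follows that $\ell(G_i)>n_{i+1}/2\ge m/(2u')$. With $g=\dim G_i$ and $v=(u')^{2d}$, we obtain

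$$(mL)^g\cdot G_i\le(4du')^d\le v,\qquad 2n_i\le m/v^\kappa,\qquad u\le v,\qquad v^{7d}\le u^{\theta^d}.\tag{12}$$

*The bound on $m$.* Take $u=u_0$. Proposition 5.3 gives $m\le u_1:=2^{u_0^{\theta^d}}$.

*The bound on the volume.* Repeat the construction with $u=u_1$. Since $m\le u\le v$, (12) gives $2n_i\le1$.

Suppose $i\ge1$. Then $n_i\ge\ell(X)$, so $\Delta=\Delta_i+\Gamma_*\prec2n_i$. The subvariety $G_i$ is still an exceptional centre of $(X,\Delta)$, because it is not contained in $\operatorname{Supp}\Gamma_*$. There is also a non-klt centre inside $\operatorname{Supp}\Gamma_*$.

As $-(K_X+\Delta)$ is ample, the non-klt locus is connected. So another non-klt centre meets $G_i$. This contradicts Proposition 5.3 with $n=2n_i$. Hence $i=0$, and

$$(mL)^d\le v\le u_1^{\theta^d}\le2^{u_0^{2\theta^d}}.$$

For arbitrary $\epsilon\le1$, apply these bounds with $\epsilon/2$. Then $u_0=16d/\epsilon\le(2/\epsilon)^{d+3}$. Since $\theta\le2^{2d+5}$, we have $2(d+3)\theta^d\le2^{10d^2}$. Both $m$ and $(mL)^d$ are therefore at most $M(d,\epsilon)$. ∎

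## 7. Proof of Theorem B

Fix $r_0\ge1$ and put $M=M(r_0,1)$. We prove by induction on $r\le r_0$ that

$$b(S)\ge(\epsilon/M^{6r})^{2^r}.\tag{13}$$

This suffices, because $M(r,1)^{6r2^r}\le C_r$. The case $r=0$ is trivial.

*Reduction to a Mori fibre space.* Let $r\ge1$. Take a small $\mathbb Q$-factorialisation of $X$ and then a terminalisation. Run a $K_X$-MMP with scaling over $Z$. The crepant boundary remains effective and big over $Z$, and the log discrepancies of the pair do not change. So we may assume that $X$ is terminal and has a Mori fibre space structure $\psi:X\to Y$ over $Z$, of relative dimension $r_1\ge1$.

Write $B\sim_{\mathbb Q}C+\psi^*A$ over $Z$, with $C\ge0$ and $A$ ample. For small rational $\tau>0$ put $B_\tau=(1-\tau)B+\tau C$. Then $(X,B_\tau)$ is $(\epsilon/2)$-lc, and $K_X+B_\tau\sim_{\mathbb Q}-\tau\psi^*A$ over $Z$. Let $b_\tau$ be the function (1) for $(X,B_\tau)\to Y$.

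*The estimate over $Y$.* Let $F$ be the generic fibre of $\psi$, and $k=\mathbb C(Y)$. Since $\bar k\cong\mathbb C$, Theorem A applies to $F_{\bar k}$. So some $|-mK_F|$ maps $F$ birationally onto a variety $V$ of degree at most $M$, and $(-mK_F)^{r_1}\le M$.

As $F$ is terminal, the crepant pull-back of $B_\tau|_F$ to a resolution is at most its ordinary pull-back. Let $H$ be the free part of $|-mK_F|$ on such a resolution. The positive part of the crepant boundary then has degree at most $(-K_F)\cdot H^{r_1-1}\le M$.

Let $T$ be a prime divisor over $Y$. Near the generic point of its centre, $K_X+B_\tau\sim_{\mathbb Q}0$, so the pair is given by a form. This form is $(\epsilon/2)$-lc near $\operatorname{ord}_T$ and has polar degree at most $M$ on $V$. Proposition 3.3 gives

$$b_\tau(T)\ge\big(\epsilon/(2M^{5r_1})\big)^{2^{r_1}}\ge2\epsilon_1,\qquad \epsilon_1:=(\epsilon/M^{6r_1})^{2^{r_1}}.$$

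*Induction.* Apply (CBF) on a high resolution $W\to Y$, and put $B_W=\sum(1-b_\tau(T))T$. We may assume that $B_W$ has simple normal crossing support and that $W$ contains any one prescribed divisor $T_0$.

The divisor $M_W+\tau A|_W$ is nef and big over $Z$. Up to $\mathbb Q$-linear equivalence over $Z$, write it as a general ample divisor plus a very small multiple of a fixed effective divisor. This gives $M'\ge0$ with $(W,B_W+M')$ sub-$\epsilon_1$-lc.

Let $B_Y$ be the push-forward of $B_W+M'$. Then $(Y,B_Y)\to Z$ is an $\epsilon_1$-lc Fano type fibration of relative dimension $r-r_1$, and $a(T_0,Y,B_Y)\le b_\tau(T_0)$.

Now let $\operatorname{ord}_E|_{\mathbb C(Z)}=e\operatorname{ord}_S$ with $e\ge1$. Choose $T_0$ so that $\operatorname{ord}_E|_{\mathbb C(Y)}$ is a multiple of $\operatorname{ord}_{T_0}$. By induction,

$$a(E,X,B_\tau)\ge e\,\big(\epsilon_1/M^{6(r-r_1)}\big)^{2^{r-r_1}}\ge e\,(\epsilon/M^{6r})^{2^r}.$$

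Letting $\tau\to0$ proves (13).

For the last assertions, return to the original pair. A fibre component $E$ of multiplicity $e$ over a codimension one point satisfies $e\delta\le a(E,X,B)\le1$. If $K_Z$ is $\mathbb Q$-Cartier, the negativity lemma gives $a(S,Z,0)\ge b(S)$, because the discriminant on $Z$ is effective and the moduli part is nef over $Z$. ∎

## 8. Proof of Corollary C

(1) Fix a divisor $E$ over $X$ with $\operatorname{ord}_E\Gamma>0$, and a rational $c\in(0,\epsilon)$. Choose a general effective $B\sim_{\mathbb Q}-K_X$ such that $(X,B)$ is $c$-lc and $\operatorname{ord}_EB=0$. Write $\operatorname{div}h=l(\Gamma-B)$ with $l$ large and divisible.

Apply Lemma 3.4 with $\operatorname{div}\omega=-B$ and with $c$ in place of $\epsilon$. On $X\times\mathbb A^1$,

$$-\operatorname{div}\omega'=B\times\mathbb A^1+\tfrac1l\operatorname{div}(h+\lambda t^{cl})+(1-c)(X\times0)\ge0.$$

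This defines a $c$-lc Fano type fibration over a neighbourhood of $0$. Apply Theorem B to the Gauss extension of $\operatorname{ord}_E$ with $w(t)=\operatorname{ord}_E\Gamma/c$. We get

$$a(E,X,0)\ge c^{2^d-1}\operatorname{ord}_E\Gamma/C_d.$$

Let $c\to\epsilon$.

(2) If the volume were larger, some effective $\Gamma\sim_{\mathbb Q}-K_X$ would have multiplicity greater than $d/\alpha$ at a smooth point. This contradicts (1).

(3) We use two facts about the normalised volume of a closed point $x\in X$.

- By [BJ, Theorems A and D], assertion (1) implies $\widehat{\rm vol}(x,X)\ge\alpha^d(-K_X)^d$.
- By [XZ, Corollary 1.4], the Cartier index of $K_X$ at $x$ is at most $d^d/\widehat{\rm vol}(x,X)$.

Theorem A gives $(-K_X)^d\ge M(d,\epsilon)^{-d}$, since a birational system has volume at least one. So every local index is at most $J$, and $A=-J!\,K_X$ is Cartier.

Kollár's theorem [Ko1] says that on a projective klt $d$-fold, $|2(d+1)(d+2)!\,A|$ is free if $A$ is nef and Cartier and $A-K_X$ is nef and big. Let $A'$ be this multiple of $A$. By vanishing, $\mathcal O_X(dA')$ is $0$-regular with respect to the free ample divisor $A'$. Hence $(d+1)A'$ is very ample. ∎
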